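# The First Excited Level of a Bipartite Heisenberg Antiferromagnet Is a Triplet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Heisenberg antiferromagnet with a singlet ground state, on any connected bipartite graph and with arbitrary spins and couplings, has spectral gap equal to its singlet–triplet gap. We also show that the antiferromagnetic chain of any half-odd-integer spin has gapless triplet excitations, and that its spin correlations do not decay exponentially. This excludes the gapped, dimerized alternative left open by the Lieb–Schultz–Mattis theorem. The same method gives an explicit magnetization plateau for a class of ferrimagnets.

## I. Introduction and main result

For Heisenberg models on bipartite graphs, Lieb and Mattis [1] (see also [2, footnote 6]) found the spin of the ground state. They also showed that, from that value on, the lowest energy at total spin $S$ increases with $S$. For an antiferromagnet with equal sublattices, this puts a singlet at the bottom of the spectrum and the lowest triplet below every level of higher spin. The theorem says nothing about the *other singlets*. It is commonly assumed that none of them lies below the triplet, and low singlets are read as a sign of frustration. A chain that dimerizes with a spin gap has just such a low singlet, and this is the possibility that the Lieb–Schultz–Mattis argument [3,4] cannot exclude.

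Here we prove the assumption for the whole Lieb–Mattis class. Take finitely many sites, at least two, divided into sublattices $A$ and $B$ and carrying spins $s_x\in\{\frac12,1,\frac32,\dots\}$. Let
$$
H=\sum_{\{x,y\}}J_{xy}\,\mathbf S_x\cdot\mathbf S_y, \tag{1}
$$
with $J_{xy}\ge0$ between the sublattices and $J_{xy}\le0$ within each. We assume that the nonzero couplings form a connected graph. Let $\mathcal S_A\ge\mathcal S_B$ be the sums of the spins on the sublattices, and put $\mathcal S=\mathcal S_A+\mathcal S_B$ and $S_0=\mathcal S_A-\mathcal S_B$.

Write $E(S)$ for the lowest energy at total spin $S$. Write $E_0(M)\le E_1(M)$ for the two lowest eigenvalues, counted with multiplicity, in the sector $S^3=M$. By [1,2], the ground states form one multiplet of spin $S_0$, and $E_0(M)=E(\max\{|M|,S_0\})$.

**Theorem 1.** *For every eigenvalue $M$ of $S^3$ with $|M|<\mathcal S$,*
$$
E_0(M)\;\le\;\tfrac12\big[E_0(M-1)+E_0(M+1)\big]\;\le\;E_1(M). \tag{2}
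$$
*In particular, if $S_0=0$, the spectral gap of $H$ equals $E(1)-E(0)$.*

The last claim is the case $M=0$, because every multiplet of integer spin meets that sector. The corresponding statement for ferromagnets is that the first excited level has spin $\mathcal S-1$. It was proved for chains by Nachtergaele and Starr [5], and for all graphs by Caputo, Liggett and Richthammer [6]. We know of no earlier proof for antiferromagnets on general graphs or with general spins.

Our second result concerns the half-odd-integer part of Haldane's conjecture [7].

**Theorem 2.** *Let $s\in\{\frac12,\frac32,\dots\}$ and let $H=\sum_x\mathbf S_x\cdot\mathbf S_{x+1}$ on a ring of even length $L\ge4$.*

*(a) $E(1)-E(0)\le 4\pi^2s(s+1)/(3L)$.*

*(b) Let $\omega$ be any limit point of the ground states as $L\to\infty$, and let $G(r)=\omega(S^3_0S^3_r)$. Then $\sum_{r\ge1}r\,|G(r)|=\infty$.*

Affleck and Lieb [4] found an excitation of energy $O(1/L)$, but not its spin. Aizenman and Nachtergaele [8] proved the dichotomy between slow decay and broken translation symmetry. For $s=\frac12$, the Bethe ansatz and planar loop methods [8,9] are available. For $s\ge\frac32$ the gapped alternative has, to our knowledge, remained open. On the integer side, a proof of the spin-one gap was recently announced [10].

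As in [5], a spin $s$ is treated as $2s$ symmetrized spins $\frac12$. There, neighbouring values of the total spin are compared by adjoining a spin $\frac12$, which merges them into one sector of a larger system, and Perron–Frobenius positivity does the rest. We adjoin a partner to every spin $\frac12$ at once. The positivity used in [5] needs noncrossing diagrams, and hence a chain. We use stability of polynomials, which holds on every graph.

Zero-freeness for Heisenberg models goes back to Asano and to Suzuki and Fisher [11], and has recently been applied to ground states [12]. Borcea, Brändén and Liggett [13] proved that the ferromagnetic semigroup preserves stability. The left inequality in (2) is a familiar kind of consequence of stability. The right inequality is the new one.

## II. The Proof

Replace each site $x$ by $2s_x$ spins $\frac12$, which we call *strands*. Couple strands $i,j$ at different sites $x,y$ by $J_{ij}=J_{xy}$. The resulting Hamiltonian $\tilde H$ restricts to $H$ on the vectors that are symmetric at every site.

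For a set $D$ of strands, take the Ising vector whose down spins are $D$, and multiply it by $-1$ for each strand of $D$ lying in $A$. Identify this vector with the monomial $z^D=\prod_{i\in D}z_i$. Then
$$
\tilde H=\text{const}-\tfrac12\mathcal L,\qquad \mathcal L=\sum_{\{i,j\}}\mathcal L_{ij},\qquad \mathcal L_{ij}=J_{ij}(1-P_{ij}),
$$
where $P_{ij}$ is the exchange. The operator $\mathcal L_{ij}$ acts only on $z_i$ and $z_j$. It annihilates $1$ and $z_iz_j$, and
$$
\mathcal L_{ij}z_i=J_{ij}z_i+|J_{ij}|z_j,\qquad \mathcal L_{ij}z_j=J_{ij}z_j+|J_{ij}|z_i. \tag{3}
$$
An *arc* (singlet) between opposite sublattices is the factor $z_i+z_j$.

On polynomials of degree $k$, which form the sector $M=\mathcal S-k$, the matrix of $\mathcal L$ is symmetric and irreducible, with nonnegative off-diagonal entries. Its top eigenvalue $\Lambda_k$ is therefore simple, with a strictly positive unit eigenvector $\phi_k$. By uniqueness, $\phi_k$ is symmetric at every site. So $\tilde H$ and $H$ have the same $E_0(M)$, and $E_1(M)$ for $\tilde H$ is at most that for $H$.

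Both theorems rest on the following inequality. We abbreviate $R\cup\{i\}$ to $Ri$.

**Theorem 3.** *Let $t\ge0$, let $W$ be a set of strands, and let $\rho$ be the partial trace of $e^{t\mathcal L}$ over the strands outside $W$. For distinct $i,j\in W$ and $R\subset W\setminus\{i,j\}$, put*
$$
a=\sqrt{\rho(Ri,Ri)\,\rho(Rj,Rj)},\qquad b=\rho(Ri,Rj),\qquad c=\sqrt{\rho(R,R)\,\rho(Rij,Rij)}.
$$
*Then each of $a,b,c$ is at most the sum of the other two.*

We first deduce Theorems 1 and 2 from it.

*Proof of Theorem 1.* Let $k=\mathcal S-M$ and $\bar\Lambda=\frac12(\Lambda_{k-1}+\Lambda_{k+1})$. Let $\lambda_1>\lambda_2\ge\cdots$ be the eigenvalues of $\mathcal L$ in degree $k$, with real orthonormal eigenvectors $f_1=\phi_k,f_2,\dots$. It suffices to show that $\lambda_2\le\bar\Lambda\le\lambda_1$.

The function $f_2/f_1$ is not constant, and any two $k$-sets are joined by a sequence of single exchanges. Hence there are $R,i,j$, with $|R|=k-1$, such that
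$$
\delta=f_1(Ri)f_2(Rj)-f_1(Rj)f_2(Ri)\ne0.
$$
Apply Theorem 3 with $W$ the set of all strands. The spectral theorem gives
$$
a,b\le e^{t\lambda_1},\qquad \phi_{k-1}(R)\,\phi_{k+1}(Rij)\,e^{t\bar\Lambda}\le c\le e^{t\bar\Lambda}.
$$
Letting $t\to\infty$ in $c\le a+b$ yields $\bar\Lambda\le\lambda_1$.

Next, $a^2-b^2$ is a principal $2\times2$ minor of $e^{t\mathcal L}$. By the Cauchy–Binet formula,
$$
a^2-b^2=\sum_{m<n}e^{t(\lambda_m+\lambda_n)}\big[f_m(Ri)f_n(Rj)-f_m(Rj)f_n(Ri)\big]^2\ge\delta^2e^{t(\lambda_1+\lambda_2)}.
$$
On the other hand, $a-b\le c$ gives
$$
a^2-b^2\le c\,(a+b)\le2e^{t(\lambda_1+\bar\Lambda)}.
$$
Letting $t\to\infty$ yields $\lambda_2\le\bar\Lambda$. ∎

*Proof of Theorem 2.* (a) We recall the trial state of [3,4]. Let $\phi$ be the ground state and $U=\exp(\frac{2\pi i}{L}\sum_xxS^3_x)$. On the sector $S^3=0$, translation by one site takes $U$ to $-U$, because $s$ is half-odd. Hence $U\phi\perp\phi$. Since $\phi$ is a real singlet, the energy of $U\phi$ exceeds $E(0)$ by
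$$
\tfrac23\big(1-\cos\tfrac{2\pi}{L}\big)\,|E(0)|.
$$
As $|E(0)|\le Ls(s+1)$, this is at most the stated bound. By Theorem 1, a bound on the spectral gap is a bound on $E(1)-E(0)$.

(b) Suppose that $\sum_{r\ge1}r|G(r)|<\infty$. Regard $\omega$ as a state of the strands. It induces a translation-invariant law $\mathbb P$ on their Ising configurations.

*Step 1: $\mathbb P$ is mixing.* Normalize $\rho$ in Theorem 3, let $t\to\infty$, and then let $L\to\infty$. This shows that the theorem holds for the reduced density matrices of $\omega$.

Let $i,j\in W$ be strands at sites $x\neq y$. Fix a configuration $R$ of the rest of $W$, and let $p_{00},p_{01},p_{10},p_{11}$ be the probabilities of its four completions at $i,j$. All entries of $\rho$ are nonnegative, so $|a-c|\le b$ gives
$$
\big|\sqrt{p_{00}p_{11}}-\sqrt{p_{01}p_{10}}\big|\le\sum_{R'}\rho(R'i,R'j)=|\omega(S_i^+S_j^-)|\le2|G(x-y)|. \tag{4}
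$$
The last step uses rotation invariance and the symmetry among the strands of a site.

Let $X$ be the configuration in a fixed finite window, and $Y$ the configuration in that window shifted by $n$. Consider any limit point of their joint law as $n\to\infty$. By (4), in this limit any variable $X_u$ and any variable $Y_v$ are conditionally independent, given any collection of the others. The chain rule for mutual information then gives
$$
I(X;Y)=\sum_{u,v}I(X_u;Y_v\mid X_{<u},Y_{<v})=0.
$$
So $X$ and $Y$ are asymptotically independent.

*Step 2: $\sum_{r\in\mathbb Z}G(r)=0$.* The ground-state infrared bound [14] states that the correlations $G_L$ on the ring satisfy
$$
0\le\sum_rG_L(r)e^{ikr}\le C_s|\tan(k/2)|
$$
for all allowed momenta $k\ne\pi$, with $C_s$ independent of $L$. Hence the spectral measure of $G$ gives mass $O(\epsilon^2)$ to $(-\epsilon,\epsilon)$. Since $G$ is summable, this measure has a continuous density, which must vanish at $0$.

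*Step 3: $\mathbb P$ is not mixing.* This step follows [8,15]. Let $m_x$ be the value of $S^3_x$, and put
$$
\theta_n=\sum_{j=1}^{\ell}(1-j/\ell)\,m_{n+j}.
$$
For $n\ge\ell$,
$$
Z:=\sum_{x=1}^nm_x+\theta_n-\theta_0=\sum_x\varphi_xm_x,
$$
where $\varphi$ rises from $0$ to $1$ with slope $1/\ell$, stays at $1$, and returns to $0$ with slope $-1/\ell$. For $r\ge1$ we have $\sum_x(\varphi_{x+r}-\varphi_x)^2\le2r\min\{1,r/\ell\}$. By Step 2,
$$
\mathbb EZ^2=-\sum_{r\ge1}G(r)\sum_x(\varphi_{x+r}-\varphi_x)^2\le2\sum_{r\ge1}r|G(r)|\min\{1,r/\ell\}.
$$
By dominated convergence we can fix $\ell$ so that $\mathbb EZ^2\le1/(4\pi^2)$ for all $n\ge\ell$.

For odd $n$, the sum $\sum_{x=1}^nm_x$ is half-odd. Therefore
$$
\operatorname{Re}\mathbb E\,e^{2\pi i(\theta_n-\theta_0)}=-\mathbb E\cos2\pi Z\le-\tfrac12 .
$$
By Step 1, the left side tends to $|\mathbb E\,e^{2\pi i\theta_0}|^2\ge0$. This is a contradiction. ∎

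*Proof of Theorem 3.* Call a polynomial *stable* if it is identically zero, or if it has no zero at which all variables have positive imaginary part. We use three known facts.

1. Stability is preserved by differentiation, by identifying two variables, by giving a variable a real value, by rescaling a variable by a positive factor, and by limits of bounded degree [16].
2. A linear operator $T$ on multiaffine polynomials in $z_1,\dots,z_n$ preserves stability if $T\prod_i(z_i+w_i)$ is stable in all $2n$ variables [17, Theorem 1.1].
3. A real multiaffine stable polynomial $F$ satisfies $\partial_iF\,\partial_jF-F\,\partial_i\partial_jF\ge0$ at every real point [18, Theorem 5.6].

We first show that $e^{t\mathcal L}$ preserves stability, also when further multiaffine variables are present. Let $T=1+\tau\mathcal L_{ij}$ and $J=J_{ij}$, with $0\le\tau|J|\le1$. By (3), the polynomial in Fact 2 is a product of factors $z_l+w_l$ and of
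$$
Q=z_iz_j+w_iw_j+(1+\tau J)(z_iw_j+z_jw_i)+\tau|J|(z_iw_i+z_jw_j).
$$
The matrix of $2Q$ has eigenvalues
$$
2+\tau(J+|J|),\qquad-\tau(J+|J|),\qquad\tau(J-|J|),\qquad\tau(|J|-J)-2.
$$
Only the first is positive.

Let $u,v$ be real vectors, with all entries of $v$ positive. Then $Q(v)>0$. If $\operatorname{Im}Q(u+iv)=0$, then $u$ is $Q$-orthogonal to $v$, so $Q(u)\le0$. In that case $\operatorname{Re}Q(u+iv)=Q(u)-Q(v)<0$. Thus $Q$ is stable, and $T$ preserves stability. By Trotter's formula and Fact 1, so does $e^{t\mathcal L}$.

Now tie each strand $l$ by an arc to a new spin $\frac12$ with variable $w_l$, and evolve the original strands only. We obtain the stable polynomial
$$
K=e^{t\mathcal L}\prod_l(z_l+w_l)=\sum_{D,D'}e^{t\mathcal L}(D,D')\;z^D\,w^{(D')^c}.
$$
It contains all sectors of the original system at once. Eliminate the strands $l\ne i,j$ as follows.

- For $l\notin W$, put $w_l=z_l$ and take the coefficient of $z_l$. This is the partial trace.
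- For $l\in R$, put $w_l=0$ and take the coefficient of $z_l$.
- For the remaining $l$, put $z_l=0$ and take the coefficient of $w_l$.

Each operation preserves stability, by Fact 1. Since $\rho$ is symmetric and conserves $S^3$, what remains is
$$
F=\rho(Rij,Rij)\,z_iz_j+\rho(R,R)\,w_iw_j+\rho(Ri,Ri)\,z_iw_j+\rho(Rj,Rj)\,z_jw_i+b\,(z_iw_i+z_jw_j).
$$
Apply Fact 3 to the variables $z_i,z_j$ at $z_i=z_j=0$. For all real $w_i,w_j$ it gives
$$
\big[\rho(Ri,Ri)\,w_j+b\,w_i\big]\big[\rho(Rj,Rj)\,w_i+b\,w_j\big]-c^2w_iw_j\ge0.
$$
The discriminant condition is $(a^2+b^2-c^2)^2\le4a^2b^2$. Since $a,b,c\ge0$, this says that $|a-b|\le c\le a+b$. ∎

## III. Extensions and Discussion

We describe three further uses of the method.

The first concerns anisotropy. In (3), the diagonal coefficient $J_{ij}$ may be replaced by any number in $[-|J_{ij}|,|J_{ij}|]$, and $Q$ still has only one positive eigenvalue. Fields along the third axis merely rescale the variables. So (2) also holds for easy-plane XXZ models with the same signs of the transverse couplings, in arbitrary longitudinal fields. In the language of hard-core bosons, the neutral gap is at least half the charge gap.

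The second concerns higher dimensions. Take the nearest-neighbour model of half-odd-integer spin on $\mathbb Z_L\times V$. Here $L$ is even, and $V\subset\mathbb Z^{d-1}$ is a box with free boundary, sides at most $L$, and an odd number of sites. Hastings, and Nachtergaele and Sims [19], proved that the spectral gap is at most $C\log L/L$. By Theorem 1, the same bound holds for the triplet gap. In particular, the spin-$\frac12$ square lattice has no spin gap on these cylinders.

The third concerns ferrimagnets. Let $S_0>0$ and $\Delta=E(S_0+1)-E(S_0)$. Since $E_0(S_0-1)=E_0(S_0)$, the inequalities (2) give
$$
E_1(S_0)\ge E(S_0)+\tfrac12\Delta,\qquad E(S)\ge E(S_0)+(S-S_0)\Delta\quad(S\ge S_0).
$$
Hence, for $0<h<\Delta$, the operator $H-hS^3$ has a unique ground state, with magnetization $S_0$ and spectral gap exactly $\min\{h,\Delta-h\}$. Spin-wave theory and numerics [20] predict that $\Delta$ stays positive in large volumes. We can prove this under an explicit condition.

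**Theorem 4.** *Suppose that every site of $A$ has spin $s_A$ and $n_A$ neighbours, all in $B$, and that every site of $B$ has spin $s_B$ and $n_B$ neighbours, all in $A$. Let all nonzero couplings equal $1$, and let the sublattice-preserving automorphisms act transitively on $A$. If $S_0>0$, then*
$$
\big|\Delta-(n_Bs_A-n_As_B)\big|\le\sqrt{2n_As_B}.
$$

*Proof.* Here $a$ and $b$ denote strands in $A$ and $B$. Their degrees are $d_A=2n_As_B$ and $d_B=2n_Bs_A$. Let $k=2\mathcal S_B$, choose $k$ disjoint arcs $u_1,\dots,u_k$, and adjoin one spin $\frac12$ with variable $w$.

Apply $e^{t\mathcal L}$ to the stable polynomial $u_1\cdots u_{k-1}(u_k+w)$. Rescale $w$, normalize, and let $t\to\infty$. This produces a stable polynomial $\phi+w\psi$, where $\phi$ and $\psi$ are positive multiples of $\phi_k$ and $\phi_{k-1}$. Both are annihilated by $\sum_a\partial_a-\sum_b\partial_b$, which represents $-S^+$, because products of arcs are.

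As in [21], we read the eigenvalue equations at the Néel configuration, here $z_a=0$, $z_b=1$. Normalize $\phi=\psi=1$ at this point, and define there
$$
\alpha_a=\partial_a\phi,\qquad\beta_b=\partial_b\phi,\qquad\Gamma_{ab}=\alpha_a\beta_b-\partial_a\partial_b\phi.
$$
Let primes denote the same quantities for $\psi$, and put $p_a=\alpha_a-\alpha_a'$ and $q_b=\beta_b-\beta_b'$.

When all $z_a=0$ we have $\phi=\prod_bz_b$, so $\beta_b=1$. Euler's identity and the annihilation property give
$$
\sum_a\alpha_a=k,\qquad\sum_ap_a=\sum_bq_b=1,\qquad\sum_a\Gamma_{ab}=1.
$$
By symmetry, $\alpha_a=\mathcal S_B/\mathcal S_A=d_A/d_B$.

For neighbouring strands, (3) reads $\mathcal L_{ab}=u(\partial_a+\partial_b)-u^2\partial_a\partial_b$, with $u=z_a+z_b$. Thus
$$
\Lambda_k=\sum_{a\sim b}(\alpha_a+\beta_b-\alpha_a\beta_b+\Gamma_{ab}),
$$
and the same formula with primes gives $\Lambda_{k-1}$. Subtracting,
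$$
2\Delta=d_B-d_A+\sum_{a\sim b}\big(p_aq_b+\Gamma_{ab}-\Gamma'_{ab}\big).
$$

Fact 3, applied to $\phi+w\psi$, gives $p_a,q_b\ge0$. It also gives, for all real $w$,
$$
\Gamma_{ab}+(\Gamma_{ab}+\Gamma'_{ab}-p_aq_b)\,w+\Gamma'_{ab}\,w^2\ge0.
$$
So $\Gamma_{ab}\ge0$, and the discriminant condition rearranges to
$$
|p_aq_b+\Gamma_{ab}-\Gamma'_{ab}|\le2\sqrt{\Gamma_{ab}\,p_aq_b}.
$$
Finally, by Cauchy–Schwarz,
$$
\sum_{a\sim b}\sqrt{\Gamma_{ab}\,p_aq_b}\le\Big(\sum_{a,b}\Gamma_{ab}\,q_b\Big)^{1/2}\Big(\sum_{a\sim b}p_a\Big)^{1/2}=\sqrt{d_A}.\qquad∎
$$

On $d$-dimensional tori, this gives a plateau of volume-independent width whenever $d(s_A-s_B)^2>s_B$. Examples are the alternating chains $(s,\frac12)$ with $s\ge\frac32$, and the $(1,\frac12)$ cubic lattice. The condition fails for the $(1,\frac12)$ chain, which we do not settle. Nor have we excluded a singlet exactly degenerate with the lowest triplet in Theorem 1, or found the decay exponent in Theorem 2.

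Theorem 1 also has a practical use. The gap of a model (1) with $S_0=0$ is the difference of the ground-state energies in the sectors $M=1$ and $M=0$. Both are accessible to Monte Carlo methods without a sign problem, and no search among the excited singlets is needed.
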